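\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Modulational instability of traveling BGK waves]{Modulational instability of traveling Bernstein--Greene--Kruskal waves in the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat the sideband instability of periodic waves that travel through a stable collisionless plasma. For waves of arbitrary amplitude, with or without trapped electrons, we reduce the unstable spectrum near the origin to a kinetic dispersion relation. We deduce that small waves are modulationally unstable if two explicit indices are nonzero, whatever their signs. This covers every small Langmuir wave in an even, compactly supported, strictly decreasing equilibrium, and it yields the trapped particle modulational instability. We also prove that long Langmuir waves in a truncated Maxwellian plasma are modulationally unstable at each amplitude below wave breaking, and we compute the growth rate.
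\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns slow modulations of periodic traveling waves of the Vlasov--Poisson system
\begin{equation}\label{E:VP}
f_t+vf_x-\Phi_xf_v=0,\qquad -\Phi_{xx}=\int f\,dv-1.
\end{equation}
Here $t,x,v\in\mathbb R$, $f$ is the phase space density of the electrons, $\Phi$ is their potential energy, and the ions form a fixed uniform background. A homogeneous state $F(v)$ that is constant near $v=c$ carries a linear wave of wave number $k$ and phase speed $c$ if
\begin{equation}\label{E:disp}
k^2=Z(c):=\int\frac{F'(v)}{v-c}\,dv.
\end{equation}
When $Z'(c)\neq0$, this defines the frequency $\omega(k)=kc$ and the group speed
\[
c_g=\omega'(k)=c+2k^2/Z'(c).
\]

The nonlinear counterparts are the waves of Bernstein, Greene and Kruskal (BGK) \cite{BGK}. They are steady solutions $(f_0,\phi)$ of \eqref{E:VP} in the frame moving with the wave. From now on $x$ and $v$ are measured in that frame, except in the argument of $F$. The electrons follow the orbits of the Hamiltonian $e=\frac12v^2+\phi(x)$.

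\begin{assumption}\label{A:wave}\rm
The steady solution $(f_0,\phi)$ has period $L$ in $x$, and
\begin{itemize}
\item[(W1)] $\phi\in C^2$ is even, with $\phi'<0$ on $(0,L/2)$,
\item[(W2)] $f_0$ is Lipschitz and tends to zero as $|v|\to\infty$,
\item[(W3)] $\nabla f_0=m\nabla e$, where $m$ is constant along orbits and $|m|\leq C(1+|v|)^{-6}$.
\end{itemize}
\end{assumption}

Orbits with $e<\max\phi$ are trapped, and those with $e>\max\phi$ are passing. Assumption (W3) lets $f_0$ be different functions of $e$ on the two families of passing orbits. This is necessary if the wave is to move relative to the plasma, that is, if the constant $j=\int vf_0\,dv$ is to be nonzero.

A \emph{growing mode} is a nonzero solution $\exp(\lambda t+i\theta x)(f_1,\psi)$ of the linearization of \eqref{E:VP}, where $\Re\lambda>0$, and $f_1\in L^1$, $\psi\in H^1$ are $L$-periodic in $x$. We call the wave \emph{modulationally unstable, with speed $s$}, if $\Im s>0$ and for every sufficiently small $\theta>0$ there is a growing mode with $\lambda=-i\theta(s+o(1))$. Such a wave is unstable to perturbations of period $nL$ for all large integers $n$.

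\medskip

The growth of sidebands on a traveling plasma wave was observed in \cite{WMO}. Several formal explanations followed. Kruer, Dawson and Sudan \cite{KDS} attributed it to the bounce motion of trapped electrons. Dewar, Kruer and Manheimer \cite{DKM} predicted a modulational instability caused by trapping, and Dodin and Fisch \cite{DF} later revised its threshold. Ichikawa and Taniuti \cite{IT} predicted another one, caused by the electrons that move at the group speed.

The rigorous theory covers other situations. Guo and Strauss \cite{GS} proved the instability of small waves near an \emph{unstable} homogeneous state. Lin \cite{Lin1,Lin2} proved instability under perturbations of twice the period, at any amplitude, when $f_0$ is a single function of $e$. His argument uses evenness in $v$ to make a dispersion operator self-adjoint, and then $j=0$. The results in \cite{PA,GL,BGHP} concern perturbations with the same period as the wave. For the fluid analogue of \eqref{E:VP}, Noble, Rodrigues and Sun \cite{NRS} found small waves to be unstable, but not modulationally so. As far as we know, no sideband instability has been proved for a BGK wave that travels through a stable plasma. We prove it here, at small and at finite amplitude.

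Write $\av{\cdot}$ for the mean over a period, $\pav{G}=\av{\int G\,dv}$, and $\bar G$ for the time average of $G$ along an orbit. For $\Im s>0$, an even $L$-periodic $\varphi\in H^1$ and $\kappa\in\mathbb C$, let $g=\varphi+\kappa v(v-s)$ and
\begin{equation}\label{def:D}
\begin{split}
D_s(\varphi,\kappa)={}&\av{\varphi'^2+4\kappa\varphi'\phi'+\kappa^2\phi'^2}+\kappa^2(s^2-2js)\\
&+\Big\langle\!\!\Big\langle m\Big(\frac{s}{s-\bar v}\,\bar g^2-\varphi^2\Big)\Big\rangle\!\!\Big\rangle .
\end{split}
\end{equation}
We say that $s$ is a \emph{characteristic speed} if the symmetric bilinear form associated with $D_s$ has a nontrivial kernel.

\begin{theorem}[Modulational instability criterion]\label{thm:crit}
Let Assumption~\ref{A:wave} hold and $\Im s_0>0$. If $s_0$ is an isolated characteristic speed, then the wave is modulationally unstable with speed $s_0$. Conversely, if there are growing modes with $\theta\to0^+$ and $i\lambda/\theta\to s_0$, then $s_0$ is a characteristic speed.
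\end{theorem}

We apply this to the waves
\begin{equation}\label{def:family}
f_0=F\big(c+\sgn(v)\sqrt{2e_+}\big)+\tau(e),
\end{equation}
where $e_+=\max(e,0)$ and $\tau$ describes an excess or a deficit of trapped electrons.

First let $F\in C^2$ have integral one, decay rapidly together with $F'$ and $F''$, and be constant near $c$. Suppose that $Z(c)=k^2>0$ and $Z'(c)\neq0$. For $a>0$, let $\tau$ be any Lipschitz function with
\begin{equation}\label{E:tau}
\tau(e)=0\quad\text{for }e\geq a,\qquad |\tau'|\leq C_0\sqrt a.
\end{equation}
For small $a$ there is a wave \eqref{def:family} with $\max\phi=a$ and wave number $k_a=k+O(a)$; see Lemma~\ref{lem:exist}. Let
\begin{align*}
i_1&=F'(c_g),\\
i_2&=\frac{k^3\omega''(k)}{c_g-c}+\frac{2(c_g-c)^2}{a^2}\pav{\tau},\\
i_3&=2\pav{a^{-1}\tau\cos k_ax-\tau'(\cos k_ax-\overline{\cos k_ax})^2}.
\end{align*}
Then $i_2=O(1)$ and $i_3=O(a)$.

\begin{theorem}[Modulational instability at small amplitude]\label{thm:small}
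Suppose that $i_1\neq0$, and fix $C_0,\delta_0>0$. If $a$ is sufficiently small and $|i_2|\geq\delta_0$, then the wave is modulationally unstable. Its speed satisfies
\begin{equation}\label{E:rate}
Z'(c)^2(s+c-c_g)^2=i_2i_3+O(a^{3/2}).
\end{equation}
If $\tau=0$, then $\Im s$ lies between two positive multiples of $a$.
\end{theorem}

Next let $\tau=0$, $c=-1$ and
\begin{equation}\label{def:Maxwell}
F(v)=C_\ep\chi(v)\exp(-v^2/2\ep^2),\qquad \int F\,dv=1,
\end{equation}
where $\chi$ is smooth, even, nonincreasing in $|v|$ and equal to one near the origin. The choice of $c$ is no restriction, by scaling and reflection. The parameter $\ep$ is the ratio of the thermal speed to the phase speed, so that small $\ep$ means a wave much longer than the Debye length. We measure the amplitude by the peak electric field $A=\max|\phi'|$. In a cold plasma the waves exist for $0<A<1$ and break at $A=1$ \cite{Dawson}.

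\begin{theorem}[Modulational instability up to wave breaking]\label{thm:large}
Let $0<A<1$, and let $\chi$ be supported in a sufficiently small interval, depending on $A$. For all sufficiently small $\ep>0$, the wave \eqref{def:family}, \eqref{def:Maxwell} of amplitude $A$ exists and is modulationally unstable, with
\[
\Im s=\gamma(A)\ep^3+o(\ep^3),
\]
where $\gamma(A)>0$ is given in \eqref{def:gamma}.
\end{theorem}

Two mechanisms are at work.
\begin{itemize}
\item[(R1)] When $i_2i_3$ is negative and of order $a$, the dispersion and the frequency shift due to trapping combine to focus the wave, and \eqref{E:rate} gives $\Im s$ of order $\sqrt a$. This is the instability of \cite{DKM,DF}.
\item[(R2)] When the two modulation speeds would otherwise be real, the electrons that move at those speeds damp one modulation and amplify the other. This is the instability of \cite{IT}. It accounts for Theorem~\ref{thm:large}, and for the absence of a sign condition in Theorem~\ref{thm:small}.
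\end{itemize}
For (R2) one must show that the wave does couple to the resonant electrons. At small amplitude the coupling constant is $Z(c)+(c_g-c)Z'(c)=3k^2$, which never vanishes.

\medskip

The plan of the proofs is taken from Hur and Pandey \cite{HP}, who, following \cite{HJ}, treated nonlocal scalar equations. One perturbs the kernel that the symmetries produce at zero Floquet exponent, divides the eigenvalue by the exponent, and reads off an index from a small determinant. Two changes are needed for \eqref{E:VP}. The zero eigenvalue has infinite multiplicity and lies in the continuous spectrum, so there is no spectral projection. We integrate along orbits instead, as in \cite{GS,Lin1}. Moreover the determinant is not a polynomial, and the argument principle replaces the discriminant. A formal theory of modulations for collisionless plasmas goes back to Dewar \cite{Dewar}. The use of an action integral in Section~\ref{sec:large} is standard in modulation theory \cite{Whitham,BNR}.

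In Section~\ref{sec:appl} we evaluate the indices for compactly supported equilibria and for deeply trapped electrons. All our results are about the linearized equations and small $\theta$. We do not treat nonlinear instability, nor the instability of \cite{KDS} at the bounce frequency.

\subsubsection*{Notation}
All forms are complex bilinear, and a bar never denotes conjugation. Let $T=v\partial_x-\phi'\partial_v$. Its flow on $(\mathbb R/L\mathbb Z)\times\mathbb R$ preserves $m\,dx\,dv$, and all orbits off the level $e=\max\phi$ are periodic. In particular $\pav{mG}=\pav{m\bar G}$. Let $L^2_m$ be the $L^2$ space of the measure $|m|\,dx\,dv$.

\section{Waves of arbitrary amplitude}\label{sec:crit}
Here we prove Theorem~\ref{thm:crit}. Since $mv=\partial_vf_0$ and $\pav{f_0}=1$,
\begin{equation}\label{E:moments}
\int mv\,dv=0,\qquad \pav{mv^2}=-1,\qquad \pav{mv^3}=-2j.
\end{equation}
Differentiating the Poisson equation gives
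\begin{equation}\label{def:H}
H\phi'=0,\qquad\text{where}\quad H=-\partial_x^2-\int m\,dv.
\end{equation}

\subsection{The spectral problem}
A growing mode solves
\[
(\lambda+T+i\theta v)f_1=m(T+i\theta v)\psi,\qquad -(\partial_x+i\theta)^2\psi=\int f_1\,dv.
\]
Let $\lambda=-i\theta s$, with $\theta>0$ and $\Im s>0$. The first equation is equivalent to $f_1=m(\psi-Q\psi)$, where $Q=\lambda(\lambda+T+i\theta v)^{-1}$. If $(X(t),V(t))$ is the orbit through $(x,v)$, then
\begin{equation}\label{def:Q}
QG=\lambda\int_0^\infty\exp\big(-\lambda t+i\theta(X(-t)-x)\big)\,G(X(-t),V(-t))\,dt.
\end{equation}
The norm of $Q$ on $L^2_m$ is at most $|s|/\Im s$. A growing mode exists if and only if the form
\[
\A(\psi,\tilde\psi)=\av{\tilde\psi(H-2i\theta\partial_x+\theta^2)\psi}+\pav{m\tilde\psi Q\psi}
\]
on periodic $H^1$ functions has a nontrivial kernel.

The form degenerates along the translation mode $\phi'$ as $\theta\to0$. We compensate by writing
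\[
\psi=\varphi+\frac{\kappa}{i\theta}\phi',\qquad \tilde\psi=\tilde\varphi-\frac{\tilde\kappa}{i\theta}\phi',
\]
where $\varphi,\tilde\varphi$ belong to $\mathcal X=\{\varphi\in H^1:\av{\varphi\phi'}=0\}$. Let $Q^t=\lambda(\lambda-T+i\theta v)^{-1}$ be the transpose of $Q$. Since
\[
(\lambda\pm T+i\theta v)v=\mp\phi'+i\theta v(v-s),
\]
we have
\[
Q\psi=Qg+\kappa sv,\qquad Q^t\tilde\psi=Q^t\tilde g+\tilde\kappa sv,
\]
with $g=\varphi+\kappa v(v-s)$ and $\tilde g=\tilde\varphi+\tilde\kappa v(v-s)$. Together with \eqref{E:moments} and \eqref{def:H}, this gives the exact formula
\begin{equation}\label{E:exact}
\begin{split}
\A(\psi,\tilde\psi)={}&\av{\tilde\varphi(H-2i\theta\partial_x+\theta^2)\varphi}+2\kappa\av{\phi'\tilde\varphi'}+2\tilde\kappa\av{\phi'\varphi'}\\
&+\kappa\tilde\kappa\big(\av{\phi'^2}+s^2-2js\big)+\pav{m\tilde gQg}.
\end{split}
\end{equation}
Let $\A_\theta(s)$ be the corresponding operator from $\mathcal X\times\mathbb C$ to its dual. It is holomorphic in $s$, and it is a compact perturbation of an isomorphism.

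\subsection{Proof of Theorem~\ref{thm:crit}}
Substitute $t=t'/\theta$ in \eqref{def:Q}. On a periodic orbit, $\theta(X(-t'/\theta)-x)=-\bar vt'+O(\theta)$, and $g$ evaluated at time $-t'/\theta$ converges weakly in $t'$ to $\bar g$. Therefore
\[
Qg\longrightarrow-is\int_0^\infty\exp(i(s-\bar v)t')\,\bar g\,dt'=\frac{s}{s-\bar v}\,\bar g
\]
almost everywhere as $\theta\to0$. Since $|Qg|\leq C(1+v^2)$, the convergence holds in $L^2_m$. The map $(\varphi,\kappa)\mapsto g$ is compact into $L^2_m$, so $\A_\theta(s)$ converges in norm to an operator $\A_0(s)$. By Vitali's theorem the convergence is locally uniform in $s$.

Every orbit is symmetric under $x\mapsto-x$. Hence $\int m\,dv$ is even, $\bar\varphi=0$ for odd $\varphi$, and $\A_0(s)$ splits into two blocks. On the pairs $(\varphi,\kappa)$ with $\varphi$ even, it is the form $D_s$. On the odd functions in $\mathcal X$, it is $H$. The latter block is invertible, because an odd solution of $H\varphi=0$ is a multiple of $\phi'$. So $\A_0(s)$ fails to be invertible exactly at the characteristic speeds. The converse statement in the theorem follows, since invertibility is an open condition.

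Now let $s_0$ be an isolated characteristic speed, and take a small disk about it. On the boundary, $\A_\theta(s)^{-1}$ exists and is bounded uniformly for small $\theta$. Suppose that $\A_\theta$ were invertible throughout the disk along a sequence $\theta\to0$. The maximum principle would bound $\A_\theta(s_0)^{-1}$, and $\A_0(s_0)$ would be invertible, which is false. Thus for every small $\theta$ the operator $\A_\theta(s)$ has a kernel at some point of the disk. The disk is arbitrarily small, and the theorem follows. \qed

\medskip

For later use, let $\Theta=s\bar g/(s-\bar v)$. A pair $(\varphi,\kappa)$ lies in the kernel of $D_s$ if and only if
\begin{gather}
H\varphi-2\kappa\phi''+\int m\Theta\,dv=0,\label{E:E1}\\
2\av{\varphi'\phi'}+\kappa\av{\phi'^2}+\kappa(s^2-2js)+\pav{m\Theta v(v-s)}=0.\label{E:E2}
\end{gather}

\section{Waves of small amplitude}\label{sec:small}
In this section the hypotheses of Theorem~\ref{thm:small} hold. We evaluate $Z'$ and $Z''$ at $c$, and put $s_g=c_g-c=2k^2/Z'$. The following is proved in Appendix~\ref{sec:exist}.

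\begin{lemma}[Existence]\label{lem:exist}
For small $a$ there is a wave \eqref{def:family} with $\max\phi=a$ that satisfies Assumption~\ref{A:wave}. Moreover $\phi=a\cos k_ax+O(a^2)$ in $C^2$, where $k_a=2\pi/L$, and
\begin{equation}\label{E:ka}
k_a^2-k^2=2a^{-1}\pav{\tau\cos k_ax}+O(a^2)=O(a).
\end{equation}
\end{lemma}

\subsection{Expansion of $D_s$}
Let $\varsigma=\overline{(v-\bar v)^2}$ and $h=\bar\varphi+\kappa\varsigma$, so that $\bar g=h+\kappa\bar v(\bar v-s)$. Expanding \eqref{def:D} and using \eqref{E:moments}, we obtain
\begin{equation}\label{E:D2}
\begin{split}
D_s={}&\av{\varphi'^2+4\kappa\varphi'\phi'+\kappa^2\phi'^2}-\pav{m(\varphi-\bar\varphi-s\kappa(v-\bar v))^2}\\
&+\pav{m(s\kappa^2v(v-\bar v)^2+2\kappa\varsigma h-\kappa^2\varsigma^2)}+\Big\langle\!\!\Big\langle\frac{m\bar v}{s-\bar v}h^2\Big\rangle\!\!\Big\rangle.
\end{split}
\end{equation}
Write $\varphi=\varphi_0+\varphi_1\cos k_ax+\varphi_\perp$, where $\varphi_\perp$ contains the higher harmonics. Let $\kappa=\kappa_1/a$ and $y=(\varphi_1,\kappa_1,\varphi_\perp)$.

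Two families of orbits contribute to \eqref{E:D2}. On the trapped orbits, $m=\tau'$, $\bar v=0$ and $v=O(\sqrt a)$. Terms odd in $v$ integrate to zero there, while $\pav{|\tau'|}=O(a)$ and $\pav{\tau'v^2}=-\pav{\tau}$.

The passing orbits are labeled by $w=\sgn(v)\sqrt{2e}$. They contribute only for $|w|\geq w_0$, with $w_0>0$ fixed, because $F$ is constant near $c$. On them $v=w\sqrt{1-2\phi/w^2}$, $m\,dv=F'(c+w)\,dw/v$ and $\bar G=\av{G/v}/\av{1/v}$. Hence
\begin{equation}\label{E:passing}
\begin{gathered}
\bar v=w+O(a^2),\qquad v-\bar v=-aw^{-1}\cos k_ax+O(a^2),\\
h=\varphi_0+\frac{a}{2w^2}(\varphi_1+\kappa_1)+O(a^2\|y\|).
\end{gathered}
\end{equation}
These functions are holomorphic in $w$, and the estimates persist for complex $w$ near $s_g$. The last term of \eqref{E:D2} equals $\int F'(c+w)h^2(s-\bar v)^{-1}dw$. Note that
\[
\int F'(c+w)w^{-n}\,dw=k^2,\ Z',\ \tfrac12Z''\qquad\text{for } n=1,2,3.
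\]

We consider $|s-s_g|\leq r$, with $r$ small and independent of $a$. Call a quantity \emph{regular} if it is holomorphic in $s$ near this disk and real for real $s$. Let $w_s$ be the solution of $\bar v(w_s)=s$ near $s_g$. We use $h_*=h(w_s)$ as a variable in place of $\varphi_0$. The difference $h-h_*$ depends only on $y$, and $(h-h_*)/(s-\bar v)$ is regular. Therefore
\[
2D_s=2R(s)h_*^2+2h_*\ell(y)+D'(y),\qquad R(s)=\int\frac{F'(c+w)}{s-\bar v(w)}\,dw,
\]
where the linear form $\ell$ and the quadratic form $D'$ are regular.

By \eqref{E:passing} and the identity $(w^{-2}-s^{-2})/(s-w)=(s+w)/(sw)^2$,
\begin{align*}
\ell(y)&=2\int F'(c+w)\frac{h-h_*}{s-\bar v}\,dw+2\kappa\pav{m\varsigma}\\
&=a\,\frac{k^2+sZ'}{s^2}\,\varphi_1+O(a|\kappa_1|+a^2\|y\|).
\end{align*}
Likewise
\[
D'(y)=2\beta\varphi_1\kappa_1+\delta\kappa_1^2+2\av{\varphi_\perp'^2-k^2\varphi_\perp^2}+O(a\|y\|^2),
\]
where
\[
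\beta(s)=2k^2-sZ',\qquad \delta(s)=k^2+sZ'-\tfrac12s^2Z''+2s^2a^{-2}\pav{\tau}.
\]
Differentiating \eqref{E:disp} twice in $k$ shows that
\begin{equation}\label{E:omega}
k^3\omega''/s_g=3k^2-\tfrac12s_g^2Z''.
\end{equation}
Thus $\beta(s_g)=0$ and $\delta(s_g)=i_2$.

We need the coefficient of $\varphi_1^2$ in $D'$ more precisely. On passing orbits $\overline{\cos k_ax}=O(a)$. Since $\av{\phi\cos^2k_ax}=O(a^2)$, these orbits contribute $-k^2+O(a^2)$. By \eqref{E:ka} the coefficient is therefore
\[
k_a^2-k^2-2\pav{\tau'(\cos k_ax-\overline{\cos k_ax})^2}+O(a^2)=i_3+O(a^2).
\]

\subsection{Proof of Theorem~\ref{thm:small}}
The $\varphi_\perp$ block is uniformly invertible. It is coupled to $h_*$ at order $a^2$, and to $\varphi_1,\kappa_1$ at order $a$. Eliminating it leaves a symmetric matrix $(d_{pq})_{p,q=0,1,2}$ in the variables $(h_*,\varphi_1,\kappa_1)$, with
\begin{align*}
d_{00}&=2R+O(a^4),& d_{01}&=a(k^2+sZ')s^{-2}+O(a^2),& d_{02}&=O(a),\\
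d_{11}&=i_3+O(a^2),& d_{12}&=\beta+O(a),& d_{22}&=\delta+O(a).
\end{align*}
Everything here is regular except $R$.

Use $\bar v$ as the variable of integration in $R$. The Plemelj formula shows that $R$ is H\"older continuous on the closed upper half disk, uniformly in $a$, and that $\Im R(s_g)\to-\pi i_1\neq0$ as $a\to0$. So $\Im d_{00}$ stays away from zero if $r$ and $a$ are small. The characteristic speeds in the half disk are then the zeros of
\[
\Delta(s)=d_{12}^2-d_{11}d_{22}+\frac{P}{d_{00}},\qquad P=d_{01}^2d_{22}-2d_{01}d_{02}d_{12}+d_{02}^2d_{11}.
\]
Since $k^2+s_gZ'=3k^2$,
\[
P=a^2\big(9k^4s_g^{-4}i_2+O(r+a)\big).
\]
Fix $r$ so small that $|P|$ is comparable to $a^2$. On the diameter we have $\Im\Delta=P\Im(1/d_{00})\neq0$. On the arc we have $\Delta=Z'^2(s-s_g)^2+O(a)$. By Lemma~\ref{lem:count}, $\Delta$ has exactly one zero $s$ in the open half disk, and Theorem~\ref{thm:crit} gives the instability.

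At that zero $d_{12}^2=O(a)$, so $s-s_g=O(\sqrt a)$, and \eqref{E:rate} follows. If $\tau=0$, then $d_{11}=O(a^2)$, whence $d_{12}$ and $s-s_g$ are $O(a)$. By regularity, $\Im(d_{11}d_{22})=O(a^3)$ and $\Im P=O(a^3)$. So $|\Im d_{12}^2|$ is comparable to $a^2$. On the other hand $|\Im d_{12}^2|\leq Ca\Im s$. Hence $\Im s$ is comparable to $a$. \qed

\section{Long waves of finite amplitude}\label{sec:large}
We turn to Theorem~\ref{thm:large}. All the electrons are now passing, with $v>0$, and $f_0=\mu(e):=F(\sqrt{2e}-1)$. The profile solves
\begin{equation}\label{E:quad}
\tfrac12\phi'^2+V(\phi)=\Pi,\qquad V(\phi)=-\phi-\nu\big[\sqrt{2(e-\phi)}\big],
\end{equation}
where $\Pi$ is a constant and $\nu[\Psi]=\int\mu\Psi\,de$. The function $V$ is convex, with its minimum at $0$, so the amplitude is $A$ when $\Pi=V(0)+A^2/2$. Define
\[
j=\nu[1],\qquad e_0=\nu[e]/j,\qquad \sigma=\nu[(e-e_0)^2],\qquad W=\Pi+e_0+j^2/2.
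\]
For our wave $j=1$, $e_0=\frac12+\frac32\ep^2+O(\ep^4)$, $\sigma=\ep^2+O(\ep^4)$ and $W=A^2/2+O(\ep^2)$.

\subsection{The action integral}
Consider first the cold case $\nu[\Psi]=j\Psi(e_0)$. With $u_0=\sqrt{2(e_0-\phi)}$, equation \eqref{E:quad} reads $\phi'^2+(u_0-j)^2=2W$. For $0<2W<j^2$ it is solved by
\[
u_0=j+\sqrt{2W}\cos\alpha,\qquad dx=u_0\,d\alpha.
\]
Put $M_n=\frac1{2\pi}\int_0^{2\pi}u_0^{-n}d\alpha$. In particular $M_2=j(j^2-2W)^{-3/2}$.

Let $\mathcal B$ be a small closed disk centered at $e=\frac12$, of radius less than $\frac14(1-A)^2$. Let $\Hc$ be the space of functions continuous on $\mathcal B$ and holomorphic inside, with the supremum norm. Take $\chi$ so that $\mu$ is supported in the concentric disk of half the radius. By Taylor's formula,
\begin{equation}\label{E:nu}
\nu[\Psi]=j\Psi(e_0)+\tfrac12\sigma\Psi''(e_0)+O(\ep^3\|\Psi\|).
\end{equation}
Thus $V$ is close to the cold potential, and the wave exists for small $\ep$.

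We now let $(\nu,\Pi)$ vary in $\Hc^*\times\mathbb C$ near the cold value, and set
\[
\Sc=\int_0^L\phi'^2\,dx,\qquad \Sigma(e)=\int_0^Lu\,dx,\qquad u=\sqrt{2(e-\phi)}.
\]
Using $dx=d\phi/\sqrt{2(\Pi-V)}$, we may write $\Sc$, $L$ and $\Sigma$ as integrals over a fixed complex contour that encloses the range of the cold wave. Hence they are holomorphic in $(\nu,\Pi)$, and $\Sigma$ is holomorphic in $e$ near $\mathcal B$. A dot will denote the derivative in a direction $(\dot\nu,\dot\Pi)$, at fixed $e$. Differentiating $\Sc$, and integrating the Poisson equation over a period, we find
\begin{equation}\label{E:dS}
\dot\Sc=L\dot\Pi+\dot\nu[\Sigma],\qquad \nu[\Sigma']=L.
\end{equation}
In the cold case $\Sc=2\pi jW$, $L=2\pi j$ and, with $\eta=e-e_0$,
\begin{equation}\label{E:Sigma}
\Sigma=2\pi\big(j^2+W+\eta-\tfrac12M_2\eta^2+\tfrac12M_4\eta^3+\cdots\big).
\end{equation}

We shall also need
\[
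\E=\nu[(e-e_0)\Sigma'+\Sigma]-\Sc-j^2L.
\]
Restrict to the three-parameter family of functionals $\Psi\mapsto j\Psi(e_0)+\frac12\sigma\Psi''(e_0)$, and use $(j,W,\sigma)$ as variables. By \eqref{E:dS} and \eqref{E:Sigma}, on this family
\[
\Sc=2\pi jW-\pi\sigma M_2+O(\sigma^2),\qquad L=\partial_W\Sc,\qquad \E=(j\partial_j+3\sigma\partial_\sigma-1)\Sc.
\]
Since $j\partial_jM_2+2W\partial_WM_2=-2M_2$, it follows that
\begin{equation}\label{E:LE}
\begin{gathered}
L=2\pi(j-\Lambda)+O(\sigma^2),\qquad \E=4\pi W\Lambda+O(\sigma^2),\\
\text{where}\quad\Lambda=\tfrac12\sigma\partial_WM_2=\tfrac32\sigma j(j^2-2W)^{-5/2}.
\end{gathered}
\end{equation}

\subsection{The modulation equations}
Given $\dot\nu\in\Hc^*$, let
\[
\dot\Pi=-2j\dot j,\qquad N=\dot\Sigma-s\dot L,\qquad Y=\Sigma'-L/s,
\]
where the unperturbed quantities are those of our wave.

\begin{lemma}\label{lem:mod}
A number $s$ with $\Im s>0$ is a characteristic speed if and only if there is $\dot\nu\neq0$ such that
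\begin{equation}\label{E:mod}
\dot\nu[\Psi]=\int\mu'\,\frac NY\,\Psi\,de\qquad\text{for all }\Psi\in\Hc.
\end{equation}
For $\Psi=Y$ and $\Psi=eY$, these equations are together equivalent to
\begin{equation}\label{E:two}
\dot L=L\dot j/s,\qquad L(1-j/s)\dot W+\dot\E=0.
\end{equation}
\end{lemma}

\begin{proof}
For any $(\dot\nu,\dot\Pi)$, the derivative of the even profile has the form $\varphi+\kappa x\phi'$, with $\varphi$ even and periodic and $\kappa=-\dot L/L$. For complex directions we extend by linearity. Then
\begin{equation}\label{E:lin}
H\varphi-2\kappa\phi''=\dot\nu[1/u],\qquad \phi'\varphi'-\phi''\varphi+\kappa\phi'^2-\dot\nu[u]=\dot\Pi.
\end{equation}
Conversely, a solution of the first equation satisfies the second for some constant $\dot\Pi$. It is determined by $(\dot\nu,\dot\Pi)$, because the second equation at $x=0$ fixes $\varphi(0)$. So every solution arises in this way.

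We have $1/\bar v=\av{1/u}=\Sigma'/L$ and $\dot\Sigma=-L\av{\varphi/u+\kappa u}$. Hence $L\bar g/\bar v=-N$, and $\Theta=-N/Y$. Thus \eqref{E:E1} is equivalent to \eqref{E:mod}, for the moment with arbitrary $\dot\Pi$. Taking $\Psi=Y$, integrating by parts and using $\nu[\Sigma']=L$, we get $\dot L=L\dot j/s$, that is, $\dot j=-s\kappa$. The mean of the second equation in \eqref{E:lin} turns \eqref{E:E2} into
\[
\dot\Pi+\kappa(s^2-2js)+s\dot j=0,
\]
which is $\dot\Pi=-2j\dot j$. Also $\dot\nu=0$ if and only if $(\varphi,\kappa)=0$.

Finally, for $\Psi=eY$, an integration by parts and \eqref{E:dS} bring \eqref{E:mod} to the form
\[
\big(\E+(e_0+j^2)L\big)^{\boldsymbol\cdot}+L\dot\Pi=(L/s)(j\dot e_0+e_0\dot j)+sj\dot L.
\]
Substituting $\dot L=L\dot j/s$ and $\dot W=\dot e_0-j\dot j$ gives the second equation in \eqref{E:two}.
\end{proof}

\subsection{Reduction to two equations}
Let $s=1+\Lambda z$, with $z$ in a bounded set. If $\mathcal B$ is small, then $Y$ has exactly one zero $e_s$ in $\mathcal B$, and it is simple. It is holomorphic in $z$ and real for real $z$. By \eqref{E:nu} and \eqref{E:dS}, $L=\Sigma'(e_0)+3\pi\sigma M_4+O(\ep^3)$. Hence
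\begin{equation}\label{E:es}
e_s=\tfrac12-\ep^2b(z)+O(\ep^3),\qquad b(z)=\frac{3}{2M_2}\Big(M_4-M_2-\frac{z}{(1-A^2)^{5/2}}\Big).
\end{equation}
Here $M_2$ and $M_4$ are evaluated at $j=1$, $2W=A^2$. Since $M_4\geq M_2^2\geq M_2$, we have $\Re b>0$ for $\Re z<0$. Moreover $\Im e_s>0$ for $\Im z>0$.

Write
\[
\frac NY=\frac{p}{e-e_s}+q(e),
\]
where $p\in\mathbb C$ and $q\in\Hc$ are bounded linear functions of $\dot\nu$. Let
\begin{equation}\label{def:rho}
\rho=-\Big(\sigma\int\frac{\mu'(e)}{e-e_s}\,de\Big)^{-1},\qquad p_*=-\sigma\rho\big(\dot j+\nu[q']\big).
\end{equation}
For $\Psi=1$, equation \eqref{E:mod} says that $p=p_*$. So \eqref{E:mod} implies
\begin{equation}\label{E:high}
\dot\nu[\Psi]=\int\mu'\Big(\frac{p_*}{e-e_s}+q\Big)\Psi\,de\qquad\text{for }\Psi\in(e-e_s)^2\Hc.
\end{equation}
Conversely, suppose that \eqref{E:two} and \eqref{E:high} hold. Comparing \eqref{E:mod} and \eqref{E:high} at $\Psi=(e-e_s)Y$ gives $(p-p_*)\nu[\Sigma'']=0$, so $p=p_*$. Then \eqref{E:mod} holds for $1$, $Y$ and $(e-e_s)^2\Hc$, which span $\Hc$. Thus \eqref{E:mod} is equivalent to \eqref{E:two} and \eqref{E:high}.

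For the moment treat $\rho$ as an independent parameter near $1$. After an integration by parts, the right side of \eqref{E:high} is $O(\ep^2\|\dot\nu\|\|\Psi\|)$. By a Neumann series, \eqref{E:high} has a unique solution with prescribed $(\dot j,\dot e_0)$. It is holomorphic in $(z,\rho)$, and real when all the data are real. In the estimates below, $|\dot j|+|\dot e_0|\leq1$.

Up to $O(\ep^2)$, the solution $\dot\nu$ is tangent to the cold family. On that family, with $s=j$, \eqref{E:Sigma} gives
\[
N=-\dot e_0Y-\pi\dot M_2\eta^2+O(\eta^3),\qquad Y=-2\pi M_2\eta+O(\eta^2).
\]
Consequently
\begin{equation}\label{E:q}
q(e_0)=-\dot e_0+O(\ep^2),\qquad q'(e_0)=\frac{\dot M_2}{2M_2}+O(\ep^2)=-\dot j+\tfrac34B\xi+O(\ep^2),
\end{equation}
where
\[
B=\frac{A^2}{1-A^2},\qquad \xi=\frac{\dot W}W-2\dot j.
\]

Take $\Psi=(e-e_s)^2$ in \eqref{E:high}. We obtain
\[
\dot\sigma+2(e_0-e_s)\dot e_0=-p_*-2(e_0-e_s)q(e_0)-3\sigma q'(e_0)+O(\ep^3).
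\]
By \eqref{def:rho} and \eqref{E:q}, this is
\begin{equation}\label{E:sigma}
\dot\sigma/\sigma=3\dot j+\tfrac34(\rho-3)B\xi+O(\ep).
\end{equation}
Next take $(e-e_s)^3\Psi$ as the test function, for any $\Psi\in\Hc$. Since $e_s-e_0=O(\ep^2)$, we obtain
\[
\dot\nu[(e-e_0)^3\Psi]=3\sigma\dot e_0\Psi(e_0)+O(\ep^3\|\Psi\|).
\]
This means that, up to $O(\ep^3)$, $\dot\nu$ is the derivative of $j\Psi(e_0)+\frac12\sigma\Psi''(e_0)$ in the direction $(\dot j,\dot e_0,\dot\sigma)$. In view of \eqref{E:nu}, we may therefore compute $\dot L$ and $\dot\E$ from \eqref{E:LE}, with errors $O(\ep^3)$. After division by $\Lambda$, equations \eqref{E:two} become
\[
(z+1)\dot j=\dot\Lambda/\Lambda+O(\ep),\qquad (z+2)\dot W/W=-2\dot\Lambda/\Lambda+O(\ep).
\]
By \eqref{E:LE} and \eqref{E:sigma},
\[
\dot\Lambda/\Lambda=\dot\sigma/\sigma-4\dot j+\tfrac52B\xi+O(\ep)=-\dot j+B_\rho\xi+O(\ep),
\]
where $B_\rho=\frac14(1+3\rho)B$. In the unknowns $(\dot j,\xi)$ the system reads
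\[
(z+2)\dot j=B_\rho\xi+O(\ep),\qquad (z+2+4B_\rho)\xi=2\dot j+O(\ep).
\]
Its determinant is holomorphic in $(z,\rho)$, real for real arguments, and equal to
\begin{equation}\label{E:det}
(z+2)^2+4B_\rho(z+2)-2B_\rho+O(\ep).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:large}}
For $\ep=0$ and $\rho=1$, the determinant \eqref{E:det} has the simple root
\[
z_+(B)=-2-2B+\sqrt{4B^2+2B}<-\tfrac32,
\]
and
\[
z_+'(B)=\frac{4B+1}{\sqrt{4B^2+2B}}-2>0.
\]
By the implicit function theorem, the zero set of \eqref{E:det} near $(z_+,1)$ is a graph $z=\zeta(\rho)$. The function $\zeta$ is holomorphic, real on the real axis, and converges to $z_+(B_\rho)$ as $\ep\to0$. In particular $\zeta'(1)\to\frac34Bz_+'(B)>0$.

It remains to evaluate $\rho$ in \eqref{def:rho}. Let $z$ lie in a small closed upper half disk centered at $z_+$, and let $w_s=\sqrt{2e_s}$. Then
\[
\int\frac{\mu'\,de}{e-e_s}=\frac1{w_s}\int F'(w-1)\Big(\frac1{w-w_s}-\frac1{w+w_s}\Big)dw.
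\]
The second fraction contributes $O(1)$, and the cutoff changes the integral by an exponentially small amount. For the standard Gaussian density $G$,
\[
\int\frac{G'(v)}{v-y}\,dv=-1-i\sqrt{\pi/2}\,y+O(|y|^2)\qquad\text{as }y\to0,\ \Im y\geq0.
\]
We apply this with $y=(w_s-1)/\ep=-\ep b(z)+O(\ep^2)$, from \eqref{E:es}. It follows that $\rho$ is continuous on the closed half disk, holomorphic inside, and
\[
\rho(z)=1+i\sqrt{\pi/2}\,\ep b(z)+O(\ep^2).
\]
Therefore $\zeta(\rho(z))=z_++o(1)$ and
\[
\Im\zeta(\rho(z))=\ep\big(\tfrac34Bz_+'(B)\sqrt{\pi/2}\,\Re b(z)+o(1)\big)>0,
\]
uniformly on the half disk. So $z\mapsto\zeta(\rho(z))$ maps the closed half disk into its interior, and it has a fixed point by Brouwer's theorem. The fixed point is an isolated zero of the holomorphic function $z-\zeta(\rho(z))$. By Lemma~\ref{lem:mod}, $s=1+\Lambda z$ is an isolated characteristic speed, and Theorem~\ref{thm:crit} applies. Finally $\Im s=\Lambda\Im z=\gamma(A)\ep^3+o(\ep^3)$, where
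\begin{equation}\label{def:gamma}
\gamma(A)=\frac98\sqrt{\frac\pi2}\;\frac{B\,z_+'(B)\,b(z_+(B))}{(1-A^2)^{5/2}}>0.
\end{equation}
This proves the theorem. \qed

\section{Applications}\label{sec:appl}
We evaluate the indices of Theorem~\ref{thm:small} in two examples.

\subsection{Compactly supported equilibria}\label{sec:compact}
Let $F\in C^2$ be even, of integral one and supported in $[-v_0,v_0]$, with $F'<0$ on $(0,v_0)$. Such a homogeneous state has no growing modes. For $c>v_0$ put $\mathsf z_n=\int F(v)(c-v)^{-n}dv$. Then $k^2=\mathsf z_2$, $Z'=-2\mathsf z_3$ and $Z''=6\mathsf z_4$. Hence
\[
c_g=c-\frac{\mathsf z_2}{\mathsf z_3}=\frac1{\mathsf z_3}\int\frac{vF(v)}{(c-v)^3}\,dv\in(0,v_0),
\]
so that $i_1<0$. By \eqref{E:omega} and the Cauchy--Schwarz inequality,
\[
\delta_*:=-\frac{k^3\omega''}{c_g-c}=\frac{3\mathsf z_2(\mathsf z_2\mathsf z_4-\mathsf z_3^2)}{\mathsf z_3^2}>0.
\]
When $\tau=0$ we have $i_2=-\delta_*\neq0$.

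\begin{corollary}[Modulational instability of Langmuir waves]
For every such $F$ and every phase speed $c>v_0$, all sufficiently small waves \eqref{def:family} with $\tau=0$ are modulationally unstable, and $\Im s$ is comparable to the amplitude.
\end{corollary}

\subsection{Deeply trapped electrons}
Keep $F$ and $c$ as in Section~\ref{sec:compact}. Let $\tau$ satisfy \eqref{E:tau}, be nonincreasing, and vanish for $e\geq-(1-\eta)a$, where $\eta>0$ is small and fixed. Put
\[
S=\frac{(c_g-c)^2\pav{\tau}}{\delta_*a^2},\qquad\text{so that}\quad i_2=\delta_*(2S-1).
\]
Near the bottom of the potential well, $\phi''$ is comparable to $a$. Hence, on the support of $\tau$ and for small $a$, both $1+\cos k_ax$ and its oscillation along an orbit are $O(\overline{v^2}/a)=O(\eta)$. Since $\pav{|\tau'|v^2}=\pav{\tau}$, we find
\[
i_3=-2a^{-1}\pav{\tau}(1+O(\eta)).
\]
We substitute this in \eqref{E:rate}.

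\begin{corollary}[Trapped particle modulational instability]
Fix $S\neq\frac12$. The waves above are modulationally unstable for all sufficiently small $a$. If $S>\frac12$, then
\[
\Im s=\frac{\delta_*}{k^2}\sqrt{aS(S-\tfrac12)}\,(1+O(\eta))+O(a).
\]
\end{corollary}

A threshold and a growth rate of this form were obtained formally in \cite{DF}. The corollary shows that the wave remains unstable below the threshold, by mechanism (R2).

\begin{appendix}

\section{Proof of Lemma~\ref{lem:exist}}\label{sec:exist}
For \eqref{def:family}, the Poisson equation is $-\phi''=n_F(\phi)+n_\tau(\phi)-1$. Here $n_F(0)=1$,
\[
n_F'(y)=\int\frac{F'(c+w)\,dw}{w\sqrt{1-2y/w^2}},\qquad n_\tau(y)=\int\tau(\tfrac12v^2+y)\,dv.
\]
The function $n_F$ is analytic near $0$, with $n_F'(0)=k^2$. By \eqref{E:tau}, $n_\tau'=O(a)$ and $n_\tau=O(a^2)$ for $|y|\leq2a$.

The solution with $\phi(0)=a$ and $\phi'(0)=0$ thus satisfies $\phi''+k^2\phi=O(a^2)$. So $\phi=a\cos kx+O(a^2)$ in $C^2$ on bounded intervals, and the first positive zero of $\phi'$ is $L/2=\pi/k+O(a)$. By reflection, $\phi$ is even and $L$-periodic. Assumption~\ref{A:wave} holds, with $m=\tau'(e)+F'(c+w)/w$, where the second term is present only for $e>0$.

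Multiply the equation by $\cos k_ax$ and average. Since $\av{\phi^2\cos k_ax}=O(a^3)$, we get
\[
(k_a^2-k^2)\av{\phi\cos k_ax}=\pav{\tau\cos k_ax}+O(a^3),
\]
which gives \eqref{E:ka}. \qed

\section{Counting roots in a half disk}

\begin{lemma}\label{lem:count}
Let $s_*\in\mathbb R$, and let $\Delta$ be continuous on $\{|s-s_*|\leq r,\ \Im s\geq0\}$ and holomorphic inside. Suppose that $\Im\Delta\neq0$ on the diameter and $\Re\big(\Delta(s)/(s-s_*)^2\big)>0$ on the arc. Then $\Delta$ has exactly one zero in the interior.
\end{lemma}

\begin{proof}
Let $\vartheta_\pm\in(-\pi/2,\pi/2)$ be the arguments of $\Delta(s_*\pm r)$. Along the arc from $s_*+r$ to $s_*-r$, the argument of $\Delta$ changes by $2\pi+\vartheta_--\vartheta_+$. Along the diameter $\Delta$ avoids the real axis, so its argument changes by $\vartheta_+-\vartheta_-$. The total is $2\pi$.
\end{proof}

\end{appendix}

\begin{thebibliography}{BGHP26}

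\bibitem[BNR14]{BNR} S. Benzoni-Gavage, P. Noble and L.~M. Rodrigues, \emph{Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids}, J. Nonlinear Sci. \textbf{24} (2014), 711--768.

\bibitem[BGK57]{BGK} I.~B. Bernstein, J.~M. Greene and M.~D. Kruskal, \emph{Exact nonlinear plasma oscillations}, Phys. Rev. \textbf{108} (1957), 546--550.

\bibitem[BGHP26]{BGHP} D. Bian, E. Grenier, W. Huang and B. Pausader, \emph{Stability and instability of small BGK waves}, arXiv:2601.10030.

\bibitem[Daw59]{Dawson} J.~M. Dawson, \emph{Nonlinear electron oscillations in a cold plasma}, Phys. Rev. \textbf{113} (1959), 383--387.

\bibitem[Dew72]{Dewar} R.~L. Dewar, \emph{A Lagrangian theory for nonlinear wavepackets in a collisionless plasma}, J. Plasma Phys. \textbf{7} (1972), 267--284.

\bibitem[DKM72]{DKM} R.~L. Dewar, W.~L. Kruer and W.~M. Manheimer, \emph{Modulational instabilities due to trapped electrons}, Phys. Rev. Lett. \textbf{28} (1972), 215--217.

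\bibitem[DF12]{DF} I.~Y. Dodin and N.~J. Fisch, \emph{Adiabatic nonlinear waves with trapped particles. III. Wave dynamics}, Phys. Plasmas \textbf{19} (2012), 012104.

\bibitem[GL17]{GL} Y. Guo and Z. Lin, \emph{The existence of stable BGK waves}, Comm. Math. Phys. \textbf{352} (2017), 1121--1152.

\bibitem[GS95]{GS} Y. Guo and W.~A. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. \textbf{48} (1995), 861--894.

\bibitem[HJ15]{HJ} V.~M. Hur and M.~A. Johnson, \emph{Modulational instability in the Whitham equation for water waves}, Stud. Appl. Math. \textbf{134} (2015), 120--143.

\bibitem[HP15]{HP} V.~M. Hur and A.~K. Pandey, \emph{Modulational instability in nonlinear nonlocal equations of regularized long wave type}, arXiv:1510.04717.

\bibitem[IT73]{IT} Y.~H. Ichikawa and T. Taniuti, \emph{Nonlinear wave modulation with account of the nonlinear Landau damping}, J. Phys. Soc. Japan \textbf{34} (1973), 513--521.

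\bibitem[KDS69]{KDS} W.~L. Kruer, J.~M. Dawson and R.~N. Sudan, \emph{Trapped-particle instability}, Phys. Rev. Lett. \textbf{23} (1969), 838--841.

\bibitem[Lin01]{Lin1} Z. Lin, \emph{Instability of periodic BGK waves}, Math. Res. Lett. \textbf{8} (2001), 521--534.

\bibitem[Lin05]{Lin2} Z. Lin, \emph{Nonlinear instability of periodic BGK waves for Vlasov--Poisson system}, Comm. Pure Appl. Math. \textbf{58} (2005), 505--528.

\bibitem[NRS23]{NRS} P. Noble, L.~M. Rodrigues and C. Sun, \emph{Spectral instability of small-amplitude periodic waves of the electronic Euler--Poisson system}, Nonlinearity \textbf{36} (2023), 4615.

\bibitem[PA14]{PA} S. Pankavich and R. Allen, \emph{Instability conditions for some periodic BGK waves in the Vlasov--Poisson system}, Eur. Phys. J. D \textbf{68} (2014).

\bibitem[WMO68]{WMO} C.~B. Wharton, J.~H. Malmberg and T.~M. O'Neil, \emph{Nonlinear effects of large-amplitude plasma waves}, Phys. Fluids \textbf{11} (1968), 1761--1763.

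\bibitem[Whi74]{Whitham} G.~B. Whitham, \emph{Linear and nonlinear waves}, Wiley, New York, 1974.

\end{thebibliography}

\end{document}
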